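\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{thm}[prop]{Theorem}

\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pf}{\par\smallskip\noindent{\it Proof : }}
\newcommand{\pff}{\hfill$\Box$\par\smallskip}

\title{On Banach spaces of bounded distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Banach spaces which have no arbitrarily distortable subspace. They are exactly the spaces in which every subspace contains either $\ell_1$ or a block stable asymptotic $c_0$ basic sequence. It follows that a space of finite cotype contains $\ell_1$ or an arbitrarily distortable subspace, and that every Banach space contains a minimal subspace or an arbitrarily distortable one. The proof includes a short direct argument for the arbitrary distortion of Hilbert space.
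\end{abstract}

The solution of the distortion problem by Odell and Schlumprecht left behind the following question on equivalent norms:

\paragraph{Problem} {\em Which Banach spaces have no arbitrarily distortable subspace?}

\bigskip

Unless otherwise stated, spaces and subspaces are real, complete and infinite dimensional. The {\em distortion} of an equivalent norm $|\cdot|$ on a subspace $Y$ of $(X,\|\cdot\|)$ is the supremum of $|y|/|z|$ over $y,z\in Y$ with $\|y\|=\|z\|=1$. The space $X$ is {\em arbitrarily distortable} if for every $\lambda$ some equivalent norm has distortion at least $\lambda$ on all subspaces. It has {\em $D$-bounded distortion} if, for every equivalent norm, every subspace has a further subspace on which the distortion is at most $D$. The two properties are incompatible. Both pass to subspaces, since equivalent norms extend from subspaces, and both are isomorphic invariants if $D$ is allowed to change.

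James \cite{J} proved that $c_0$ and $\ell_1$, under any equivalent norm, have $D$-bounded distortion for all $D>1$. Schlumprecht \cite{S} built the first arbitrarily distortable space, and Odell and Schlumprecht \cite{OS} used it to distort $\ell_p$ arbitrarily for $1<p<\infty$. Every space has a subspace which is arbitrarily distortable or of bounded distortion \cite[Proposition 2.5]{OTW}, so the Problem is to describe spaces of the second kind. Such a space contains an asymptotic $\ell_p$ basic sequence for some $1\le p\le\infty$ (Milman and Tomczak-Jaegermann \cite{MT}). It also contains an unconditional basic sequence (Tomczak-Jaegermann \cite{T}), and therefore contains $\ell_1^n$'s uniformly (Maurey \cite{Ma}). These results exclude no value of $p$. Further restrictions were found in \cite{OTW} and \cite{P}; see also the survey \cite{DLT}.

The answer involves a homogeneity property of block sequences. Ferenczi, Pelczar and Rosendal \cite{FPR} studied Rosenthal's condition that every normalized block sequence have a subsequence equivalent to the basis, and showed that its uniform version characterizes $c_0$ and $\ell_p$. The condition which governs distortion takes the subsequence on the other side. It is {\em block stability}: every normalized block sequence is uniformly equivalent to the subsequences of the basis which occupy the same places.

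We prove that {\em a Banach space has no arbitrarily distortable subspace if and only if each of its subspaces contains $\ell_1$ or a block stable asymptotic $c_0$ basic sequence} (Theorem \ref{main}). We first give a general method of distortion (Proposition \ref{dist}). We then show that bounded distortion itself produces the hypotheses of this method when $p<\infty$ and $\ell_1$ does not embed (Propositions \ref{propL} and \ref{propR}). When $p=\infty$, bounded distortion produces a block stable sequence (Proposition \ref{stable}), and there is a converse (Proposition \ref{converse}). As consequences, the theorem of Maurey and Tomczak-Jaegermann extends from spaces of non-trivial type to spaces of finite cotype without $\ell_1$ (Corollary \ref{cotype}), and a space without minimal subspaces has an arbitrarily distortable subspace (Corollary \ref{minimal}).

Several ideas come from earlier work. Induction along the Schreier families, with bounded distortion used to reset the constants, is the method of \cite{T}. Proposition \ref{propR} is a variant of arguments in \cite{OTW} and \cite{P}. The orbits used in Proposition \ref{dist} were suggested by Moore's argument against idempotent means \cite{Mo}, where the size of one part of a tree decides how deeply another part is inspected. Lemma \ref{merge} is related to the domination of spreading models in \cite{AOST}, which is also used in \cite{FPR}, and to the treatment of asymptotic $c_0$ spaces in \cite{FOSZ}.

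\bigskip

Here are the precise definitions. Let $\{e_n\}_{n\ge1}$ be a basis of $X$. Vectors are finitely supported unless the context says otherwise. The coordinates of $x\in X$ and $f\in X^*$ are $x(n)$ and $f(n)$, and $Ex$, $Ef$ are their restrictions to $E\subset\N$. Inequalities such as $k<x<y$ refer to supports, and are vacuous for the zero vector. The basis is {\em asymptotic $\ell_p$} with constant $A$ if
$$A^{-1}\Big(\sum_{j=1}^k\|x_j\|^p\Big)^{1/p}\le\Big\|\sum_{j=1}^kx_j\Big\|\le A\Big(\sum_{j=1}^k\|x_j\|^p\Big)^{1/p}$$
whenever $k\le x_1<\dots<x_k$. For $p=\infty$ we use the maximum and say {\em asymptotic $c_0$}. The basis is {\em block stable} with constant $B$ if, for every partition of $\N$ into finitely many intervals $J$,
$$\|Jz\|\le\|Jx\|\ \text{ for all }J\quad\Longrightarrow\quad\|z\|\le B\|x\|.$$
We take the name from \cite{OSZ}. Besides $c_0$ and $\ell_p$, the classical examples are those of \cite{CJT}. A block stable basis is clearly unconditional. Both properties pass to block bases and, with other constants, to equivalent bases.

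From now on, until Theorem \ref{main}, $X$ has a normalized $1$-unconditional basis. Thus $\sum_{n\in E}|f(n)x(n)|\le\|Ef\|\,\|Ex\|$. A {\em block subspace} $Y=[y_i]$ is the closed span of a block sequence with rational coordinates, not necessarily normalized. Its {\em tails} are the spaces $Y_i=[y_j]_{j>i}$. We write $Z\prec Y$ if $Z$ is a block subspace contained in $Y$. Given $Y^1\succ Y^2\succ\dots$, there is a {\em diagonal} block subspace of $Y^1$, that is, one which has a tail in each $Y^k$.

When $X$ has $D$-bounded distortion we double $D$ once and for all. By the usual perturbation argument, every equivalent norm on a block subspace $Y$ then has distortion at most $D$ on some $Z\prec Y$.

\bigskip

We begin with the method of distortion. It uses two conditions on the basis.

\begin{itemize}
\item[(L)] For every $\eta>0$ there is $r$ such that, for any $x$ and any disjoint sets $E_1,\dots,E_r$, some $s$ satisfies $\|E_sx\|\le\eta\|x\|$.
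\item[(R)] For every $\eps>0$ there is $K(\eps)\ge1$ with the following property. If $\|f\|\le1$ and $I_1<\dots<I_k$ are finite intervals with $\|I_jf\|\ge\eps$ for all $j$, then $\sum_j\|I_jx\|\le K(\eps)\|x\|$ for all $x$.
\end{itemize}

Assume both, and fix $1=\eps_0>\eps_1>\dots>0$ with $2\eps_{k+1}K(\eps_k)\le2^{-k}$. Let $\|f\|\le1$ and $n\in\supp f$. Put $\kappa(0)=0$ and
$$\kappa(m)=\min\{k:\ \|[m,n]f\|\ge\eps_k\}\qquad(1\le m\le n).$$
This level records how small $f$ is between $m$ and $n$. We shall read the level as a new position and iterate. To make the iteration stable, we replace $\kappa$ by
$$\psi(\tau)=\min_{0\le m\le n}\Big(\kappa(m)+\tfrac12\max(\tau-m,0)\Big)\qquad(\tau\ge0).$$
The function $\psi$ is $\frac12$-Lipschitz, $0\le\psi(\tau)\le\tau/2$, and $\psi(\tau)\le\kappa(m)$ whenever $\tau\le m\le n$. The {\em orbit} of $(f,n)$ is the sequence $n,\psi(n),\psi(\psi(n)),\dots$, which decreases to $0$.

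For positive integers $a\le b$, let $E(f;a,b)$ be the set of $n\in\supp f$ for which the orbit of $(f,n)$ meets the real interval $[a,b]$. Then
$$\nu_{a,b}(x)=\sup_{\|f\|\le1}\ \sum_{n\in E(f;a,b)}|f(n)x(n)|$$
is a seminorm, and $\nu_{a,b}\le\|\cdot\|$.

\begin{lem}\label{windows}
Assume {\rm(L)} and {\rm(R)}, and let $\eta>0$. There are integers $r,d$ with the following property. If $d<a_1\le b_1$, if $b_s+d<a_{s+1}\le b_{s+1}$ for $s<r$, and if $x>b_r+d$ is a unit vector, then $\nu_{a_s,b_s}(x)\le\eta$ for some $s\le r$.
\end{lem}

\pf Take $r$ from (L) for $\eta/3$. Choose $k_0$ with $\eps_{k_0}\le\eta/3$ and $r2^{1-k_0}\le\eta/3$, and put $d=2k_0+2$. Suppose the conclusion fails. Then there are $f_1,\dots,f_r$ in the dual ball such that, with
$$\mu_s(E)=\sum_{n\in E}|f_s(n)x(n)|,\qquad E_s=E(f_s;a_s,b_s)\cap\supp x,$$
we have $\mu_s(E_s)>\eta$ for all $s$. Let $m_0=\min\supp x$. We remove two kinds of points from $E_s$.

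First remove the $n$ with $\|[m_0,n]f_s\|<\eps_{k_0}$. They all lie in one interval on which $f_s$ has norm less than $\eps_{k_0}$, so their $\mu_s$-measure is at most $\eta/3$.

Next remove the $n$ for which there are $t\le r$, $k\ge k_0$ and $1\le m\le n$ with
$$\|[m,n]f_t\|\ge\eps_k,\qquad\|[m,n]f_s\|<\eps_{k+1}.$$
For fixed $t$ and $k$, these points are covered by finitely many such intervals $[m,n]$. A minimal subcover splits into two families of pairwise disjoint intervals. Apply (R) to $f_t$ and to each family. The $\mu_s$-measure of the cover is then at most $2\eps_{k+1}K(\eps_k)\le2^{-k}$. Summing over $t$ and $k$, we have removed measure at most $\eta/3$.

The remaining sets $E'_s$ satisfy $\|E'_sx\|\ge\mu_s(E'_s)>\eta/3$. By (L) they are not pairwise disjoint, so there is $n\in E'_s\cap E'_t$ with $s<t$. Let $\kappa_s,\psi_s$ and $\kappa_t,\psi_t$ be the functions attached to $(f_s,n)$ and $(f_t,n)$. Because $n$ survived the second removal,
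$$\kappa_s(m)\le\max(\kappa_t(m),k_0)+1\qquad(0\le m\le n),$$
and the same holds with $s$ and $t$ exchanged. Hence $|\psi_s-\psi_t|\le k_0+1=d/2$. Both maps are $\frac12$-Lipschitz and both orbits start at $n$, so corresponding terms of the two orbits differ by at most $d$.

The orbit of $(f_t,n)$ meets $[a_t,b_t]$. Therefore the orbit of $(f_s,n)$ has a term $\tau$ with $b_s<\tau<m_0$. Because $n$ survived the first removal, the next term is
$$\psi_s(\tau)\le\kappa_s(m_0)\le k_0<a_s.$$
So this decreasing orbit misses $[a_s,b_s]$, which contradicts $n\in E_s$. \pff

\begin{prop}\label{dist}
If the basis satisfies {\rm(L)} and {\rm(R)} and $X$ does not contain $\ell_1$, then $X$ does not have bounded distortion.
\end{prop}

\pf Suppose $X$ has $D$-bounded distortion. By diagonalization there is a block subspace $Y$ such that each norm $\nu_{a,b}+\eta\|\cdot\|$, with $\eta>0$ rational, has distortion at most $D$ on some tail of $Y$. We claim that
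\begin{equation}\label{nomiddle}
\forall\delta>0\ \ \exists a(\delta)\ \ \forall b\ge a(\delta):\quad\nu_{a(\delta),b}\le\delta\|\cdot\|\ \text{ on some tail of }Y.
\end{equation}
Suppose this fails for $\delta$. Take a rational $\eta$ with $0<\eta\le\delta/(2D)$, and take $r,d$ from Lemma \ref{windows}. We can choose intervals $[a_s,b_s]$, separated as in that lemma, such that each $\nu_{a_s,b_s}$ exceeds $\delta$ at some unit vector of every tail. All unit vectors $x$ of a sufficiently far tail then satisfy $\nu_{a_s,b_s}(x)+\eta>\delta/D\ge2\eta$ for every $s\le r$. This contradicts the lemma and proves (\ref{nomiddle}).

Now put
$$a=a(1/4),\quad\eps=\eps_a/2,\quad K=K(\eps),\quad\delta=\frac1{4(K+1)},\quad a'=\max(a,a(\delta)).$$
Choose inductively a subsequence of the basis of $Y$, normalize it and call it $\{y_i\}$. Write $q_1=a'$, $q_{i+1}=\max\supp y_i$ and $b_i=q_i+2a$. By (\ref{nomiddle}) we can arrange that, for all $i$,
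$$y_i>b_i,\qquad\nu_{a',b_i}\le\delta\|\cdot\|\ \text{ on }[y_j]_{j\ge i},\qquad\nu_{a,a'}\le\tfrac14\|\cdot\|\ \text{ on }[y_j]_{j\ge1}.$$
The interval $R_i=(q_i,q_{i+1}]$ contains $\supp y_i$.

Let $\mathcal G$ be the family of all $G\subset\N$ such that $\sum_{i\in G}|c_i|\le K\|\sum_ic_iy_i\|$ for every $(c_i)\in c_{00}$. It is hereditary and closed in $2^{\N}$. Its members are finite, because $\ell_1$ does not embed in $X$. So $\mathcal G$ is a countable compact space. There is a unit vector $x=\sum c_iy_i$ with
$$\sum_{i\in G}|c_i|<1/4\qquad\text{for all }G\in\mathcal G.$$
Indeed, otherwise the map sending $\sum c_iy_i$ to the function $G\mapsto\sum_{i\in G}c_i$ would embed $[y_i]$ in $C(\mathcal G)$. Every subspace of $C(\mathcal G)$ contains $c_0$ \cite{PS}, whereas by (L) the space $X$ does not.

Take $f$ with $\|f\|=f(x)=1$. By (R), the set $G=\{i:\|R_if\|\ge\eps\}$ belongs to $\mathcal G$. Replace $f$ by its restriction to $\supp x\setminus\bigcup_{i\in G}R_i$. Then $f(x)>3/4$, and $\|R_if\|<\eps$ for all $i$. Group consecutive $R_i$'s into finite intervals $I_1<\dots<I_k$ covering $\supp f$, so that $\|I_jf\|<2\eps=\eps_a$ for all $j$ and $\|I_jf\|\ge\eps$ for $j<k$. By (R),
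$$\sum_j\|I_jx\|\le K+1.$$

Let $I_j$ begin with $R_i$, where $i=i(j)$, and let $n\in I_j\cap\supp f$. Consider the functions $\kappa,\psi$ of $(f,n)$. If $\tau>b_i$ then $\psi(\tau)\ge a$. Indeed, for $q_i<m\le n$ we have $[m,n]\subset I_j$, so $\kappa(m)\ge a$, while for $m\le q_i$ we have $(\tau-m)/2\ge a$. The orbit starts at $n>b_i$. Its first term not exceeding $b_i$ therefore lies in $[a,b_i]$. Hence $n\in E(f;a,a')\cup E(f;a',b_i)$, and
$$\frac34<f(x)\le\nu_{a,a'}(x)+\sum_j\nu_{a',b_{i(j)}}(I_jx)\le\frac14+\delta(K+1)=\frac12.$$
This is a contradiction. \pff

\paragraph{Remark} For $1<p<\infty$ the basis of $\ell_p$ obviously satisfies (L) and (R). Since $\ell_p$ embeds in all its subspaces, none of them has bounded distortion, and so $\ell_p$ is arbitrarily distortable. This proof of the theorem of \cite{OS} uses neither Schlumprecht's space nor a homeomorphism between spheres.

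\bigskip

We turn to the structure imposed by bounded distortion. Recall the Schreier families \cite{AA}. The family $S_0$ consists of the sets with at most one element. The family $S_{\alpha+1}$ consists of the unions $F_1\cup\dots\cup F_k$ with $k\le F_1<\dots<F_k$ and $F_j\in S_\alpha$. For a countable limit ordinal $\alpha$ one fixes $\alpha_n\uparrow\alpha$, and $F\in S_\alpha$ if $F$ is empty or $F\in S_{\alpha_n}$ for some $n\le\min F$. These families are hereditary and spreading, and $S_\alpha$, as a tree, has rank at least $\alpha$. We use three known facts, the first two from \cite[Section 3]{OTW} and the third due to Gasparis \cite{G}.

\begin{itemize}
\item[(S1)] If $\beta<\gamma$, then every $F\in S_\beta$ with $\min F$ large enough belongs to $S_\gamma$.
\item[(S2)] Given $\alpha$, $\delta>0$ and an infinite $M\subset\N$, there is a probability measure $\mu$, carried by a subset of $M$ which belongs to $S_{\alpha+1}$, such that $\mu(G)<\delta$ for all $G\in S_\alpha$.
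\item[(S3)] Given two hereditary families of finite subsets of $\N$, every infinite set has an infinite subset $M$ such that all members of one of the families which lie in $M$ belong to the other.
\end{itemize}

We write $mS_\alpha$ for the family of unions of at most $m$ members of $S_\alpha$. The {\em cells} of a finite set $F=\{m_1<\dots<m_k\}$ are the intervals $[1,m_1),[m_1,m_2),\dots,[m_k,\infty)$. For a block subspace $Y=[y_i]$ put $p_i=\min\supp y_i$ and $P(Y)=\{p_i:i\in\N\}$. If $F\subset P(Y)$, restriction to a cell of $F$ maps $Y$ into $Y$. If $Z\prec Y$, then $P(Z)\subset P(Y)$.

The first lemma is Bourgain's index argument \cite{B}.

\begin{lem}\label{index}
Let $\mathcal P$ be a property of finite block sequences. Suppose that for each $\alpha<\omega_1$ there is a block subspace $[y_i]$ such that $(y_i)_{i\in E}$ has $\mathcal P$ whenever $\{p_i:i\in E\}\in S_\alpha$. Then there is a block subspace such that all initial segments of its basis have $\mathcal P$.
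\end{lem}

\pf Consider the tree of finite rational block sequences all of whose initial segments have $\mathcal P$. It is countable, so if it were well founded it would have countable rank. Since the Schreier families are spreading, it contains a copy of every $S_\alpha$. Hence it has an infinite branch. \pff

A {\em gauge} $\Gamma$ assigns to each block subspace $Y$ a function $\Gamma^Y$ on its finitely supported vectors. We require that $\Gamma^Y$ be a norm, except that it may take the value $\infty$, and that
$$\|\cdot\|\le\Gamma^Z\le\Gamma^Y\ \text{ on }Z\qquad\text{whenever }Z\prec Y.$$
The gauge is {\em $C$-tame} if every block subspace contains a block subspace $Z$ with $\Gamma^Z\le C\|\cdot\|$. The next lemma prevents constants from accumulating in our inductions.

\begin{lem}\label{reset}
Let $X$ have $D$-bounded distortion and let $\Gamma_1,\Gamma_2,\dots$ be gauges. Suppose that for all $m,n$ there is an index $m*n$ such that, for $Z\prec Y$ and $t>0$,
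\begin{equation}\label{compose}
\Gamma_n^Y\ge t\|\cdot\|\ \text{ on }Z\quad\Longrightarrow\quad\Gamma^Y_{m*n}\ge t\,\Gamma_m^Z\ \text{ on }Z.
\end{equation}
If there is $C$ such that all $\Gamma_m$ are $C$-tame, then all $\Gamma_m$ are $2D$-tame.
\end{lem}

\pf Suppose that no $Z\prec Y$ satisfies $\Gamma_m^Z\le2D\|\cdot\|$. Put $m_1=m$ and $m_{i+1}=m*m_i$, and fix $k$ with $2^k>C$. Shrinking $Y$, we may assume that $\Gamma^Y_m$ and $\Gamma^Y_{m_k}$ are at most $C\|\cdot\|$.

Let $Z^0=Y$. Given $Z^i$, choose $Z^{i+1}\prec Z^i$ on which the equivalent norm $\Gamma_m^{Z^i}$ has distortion at most $D$. Some unit vector $z\in Z^{i+1}$ satisfies $\Gamma_m^{Z^i}(z)\ge\Gamma_m^{Z^{i+1}}(z)>2D$. Hence $\Gamma_m^{Z^i}\ge2\|\cdot\|$ on all of $Z^{i+1}$. By (\ref{compose}) and induction, $\Gamma^Y_{m_i}\ge2^i\|\cdot\|$ on $Z^i$. This is impossible for $i=k$. \pff

We shall twice consider gauges $\Gamma_{\alpha,m}$ and prove, by induction on $\alpha$, that they are all $2D$-tame. Both times the inductive step begins as follows.

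Fix $\alpha>0$ and $m$. For every $q$ there are $\beta(q)<\alpha$ and $n(q)\ge m$ such that any union of at most $m$ members of $S_\alpha$, each with minimum at most $q$, belongs to $n(q)S_{\beta(q)}$. This follows from the definition when $\alpha$ is a successor, and from (S1) when $\alpha$ is a limit. Call $Y$ {\em prepared} if
$$\Gamma^{Y_i}_{\beta(p_i),n(p_i)}\le2D\|\cdot\|\qquad\text{for all }i\ge1.$$
Choosing the $y_i$ one at a time and using the inductive hypothesis, we find a prepared subspace inside any block subspace, with $p_1$ as large as we wish. When $\alpha=0$ we call every $Y$ prepared. We shall use the following observation.

\begin{itemize}
\item[$(*)$] Let $F=G_1\cup\dots\cup G_m\subset P(Y)$ with $G_l\in S_\alpha$, and let $H$ be an interval which contains none of the points $\min G_l$. If $F\cap H\ne\emptyset$, then $\alpha>0$ and there is $i$ such that the vectors of $Y$ supported in $H$ lie in $Y_i$, while $F\cap H\subset P(Y_i)$ and $F\cap H\in n(p_i)S_{\beta(p_i)}$.
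\end{itemize}
To see this, let $p_i$ be the largest of the minima of those $G_l$ which meet $H$, and note that $p_i<\min H$.

\begin{prop}\label{propL}
If $X$ has bounded distortion and its basis is asymptotic $\ell_p$ with $p<\infty$, then some block basis satisfies {\rm(L)}.
\end{prop}

\pf Let $D$ and $A$ be the two constants. Define
$$\Gamma^Y_{\alpha,m}(x)=\sup\Big(\sum_{s=1}^m\|E_sx\|^p\Big)^{1/p}.$$
The supremum runs over all $F\subset P(Y)$ in $mS_\alpha$ and all partitions of $\N$ into sets $E_1,\dots,E_m$, possibly empty, which are unions of cells of $F$. This is a gauge, and $\Gamma^Y_{\alpha,m}\le m\|\cdot\|$. For fixed $\alpha$, condition (\ref{compose}) holds with $m*n=m+mn$. Indeed, if $x\in Z$ is split into $m$ parts using a set $F\subset P(Z)$, the parts lie in $Z$. Each of them may be split again into $n$ parts using a subset of $P(Y)$ in $nS_\alpha$.

We show by induction on $\alpha$ that every $\Gamma_{\alpha,m}$ is $2D$-tame. Fix $m$ and let $Y$ be prepared. In an arbitrary $Z\prec Y$ choose unit vectors $k\le x_1<\dots<x_k$, where $k=m^2$, and put $x=\sum x_j$. Consider $F=G_1\cup\dots\cup G_m$ and $E_1,\dots,E_m$ as in the definition of $\Gamma^Y_{\alpha,m}$. Let $H_j$ be the smallest interval containing $\supp x_j$.

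At most $m$ of the $H_j$ contain a point $\min G_l$. For these we use the bound $\sum_s\|E_sx_j\|^p\le m$. For the other $j$ we have $\sum_s\|E_sx_j\|^p\le(2D)^p$. This is trivial if $F\cap H_j=\emptyset$, and otherwise it follows from $(*)$, since only $F\cap H_j$ affects the splitting of $x_j$. Thus
$$\sum_s\|E_sx\|^p\le A^p\sum_j\sum_s\|E_sx_j\|^p\le A^pk\big(1+(2D)^p\big)\le(3A^2D)^p\|x\|^p.$$
So every $Z\prec Y$ contains a unit vector at which $\Gamma^Y_{\alpha,m}$ is at most $3A^2D$. By bounded distortion, $\Gamma_{\alpha,m}$ is $3A^2D^2$-tame. This constant does not depend on $m$, and Lemma \ref{reset} completes the induction.

Fix $m\ge(4D)^p$. By Lemma \ref{index} there is a block basis such that $\sum_{s\le m}\|E_sx\|^p\le(2D)^p\|x\|^p$ for all $x$ in its span and all partitions of its index set into $m$ parts. Relative to this basis, among any $m$ disjoint restrictions of $x$ there is one of norm at most $\|x\|/2$. By iteration, among any $m^k$ there is one of norm at most $2^{-k}\|x\|$. \pff

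\begin{prop}\label{propR}
If $X$ has bounded distortion, does not contain $\ell_1$, and its basis is asymptotic $\ell_p$, then some block basis satisfies {\rm(R)}.
\end{prop}

\pf Let $p>1$, and suppose there are at least $2k$ intervals as in (R). The last $k$ of them support unit vectors $u_j$ with $f(u_j)\ge\eps$, whence $k\eps\le Ak^{1/p}$. So the number of intervals is bounded in terms of $\eps$, and (R) follows.

Now let $p=1$. Let $\mathcal F(Y,\eps)$ consist of the empty set and of the sets $\{m_0<\dots<m_k\}$ for which there are $f$ with $\|f\|\le1$ and unit vectors $u_j\in Y$, supported in $[m_{j-1},m_j)$, with $f(u_j)\ge\eps$ for $1\le j\le k$. This family is hereditary. For a finite set $F$ write $\sigma_F(x)=\sum_J\|Jx\|$, the sum being over the cells of $F$. Call $Y$ {\em $\eps$-good} if there is $K$ such that $\sigma_F\le K\|\cdot\|$ on $Y$ for all $F\subset P(Y)$ in $\mathcal F(Y,\eps)$.

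Goodness passes to block subspaces. It also passes from a tail $Y_i$ to $Y$, with $K$ increased by $i+1$. If $Y$ is $\eps$-good for all $\eps$, then its basis satisfies (R): extend the functional to $X$, and let $F$ consist of the positions at which the intervals begin. By diagonalization it is therefore enough to show that, for fixed $\eps$, every block subspace $W$ contains an $\eps$-good one.

Suppose $W$ does not, and work inside $W$. Consider the gauges
$$\Sigma^Y_\alpha=\sup\{\sigma_F:\ F\in S_\alpha,\ F\subset P(Y)\}.$$
Since the basis is asymptotic $\ell_1$,
\begin{equation}\label{succ}
\Sigma^Y_\alpha\le C\|\cdot\|\quad\Longrightarrow\quad\Sigma^Y_{\alpha+1}\le(1+AC)\|\cdot\|.
\end{equation}
We prove by induction that each $\Sigma_\alpha$ is $(4D/\eps)$-tame.

First, any block subspace contains some $Y$ with $\Sigma^Y_\alpha\le C\|\cdot\|$ for a finite $C$. This is trivial for $\alpha=0$, and follows from (\ref{succ}) at successors. At a limit, choose $Y$ so that $\Sigma^{Y_i}_{\alpha_n}\le(4D/\eps)\|\cdot\|$ for all $i$ and all $n\le p_i$. Estimating the first two cells trivially, we may take $C=2+4D/\eps$.

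Let $Z\prec Y$. Apply (S3) inside $P(Z)$ to $\mathcal F(Z,\eps)$ and $S_{\alpha+1}$, and let $M$ be the resulting set. If all members of $\mathcal F(Z,\eps)$ lying in $M$ belonged to $S_{\alpha+1}$, then by (\ref{succ}) the basis vectors of $Z$ with positions in $M$ would span an $\eps$-good subspace. Hence all members of $S_{\alpha+1}$ lying in $M$ belong to $\mathcal F(Z,\eps)$.

Take $\mu$ from (S2) with $\delta=1/(2C)$, carried by $\{m_0<\dots<m_k\}\in\mathcal F(Z,\eps)$. Let $f$ and $u_j\in Z$ witness this membership, and put
$$x=\sum_{j=1}^k\mu(\{m_j\})\,u_j.$$
Then $\|x\|\ge f(x)\ge\eps/2$. If $G\in S_\alpha$ and $G\subset P(Y)$, the set of $m_j$ such that $G$ meets $[m_{j-1},m_j)$ is a spread of a subset of $G$. So it has measure less than $\delta$. Each of the other $u_j$ lies in a single cell of $G$. Therefore $\sigma_G(x)\le1+C\delta\le2$.

Thus every $Z\prec Y$ contains a unit vector at which $\Sigma^Y_\alpha$ is at most $4/\eps$, and bounded distortion completes the induction. Lemma \ref{index} now gives a block sequence which, once normalized, is equivalent to the basis of $\ell_1$. This is a contradiction. \pff

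In the asymptotic $c_0$ case we apply Lemma \ref{reset} to the operation of replacing blocks by blocks of smaller norm.

\begin{prop}\label{stable}
If $X$ has $D$-bounded distortion and its basis is asymptotic $c_0$ with constant $A$, then some block basis is block stable with constant $4AD^2$.
\end{prop}

\pf Put $c=1/(2AD)$. We say that $x\to z$ is an {\em $F$-move} if $\|Jz\|\le c\|Jx\|$ for every cell $J$ of $F$. Let $\Gamma^Y_{\alpha,m}(x)$ be the supremum of $\|x_k\|$ over all chains
$$x=x_0\to x_1\to\dots\to x_k,\qquad0\le k\le m,$$
of vectors of $Y$, in which the $l$-th step is an $F_l$-move and $F=F_1\cup\dots\cup F_k$ is a subset of $P(Y)$ belonging to $mS_\alpha$.

If $x'+x''\to z$ is an $F$-move, divide each $Jz$ in the proportion of $\|Jx'\|$ to $\|Jx''\|$. This gives $z=z'+z''$ with $F$-moves $x'\to z'$ and $x''\to z''$. Hence $\Gamma^Y_{\alpha,m}$ is subadditive, and $\Gamma_{\alpha,m}$ is a gauge. Concatenation of chains gives (\ref{compose}) with $m*n=m+n$.

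We show by induction on $\alpha$ that every $\Gamma_{\alpha,m}$ is $2D$-tame. Fix $m$ and let $Y$ be prepared, with $p_1\ge3^m(2m+1)$. By Lemma \ref{reset} it suffices to prove that $\Gamma^Y_{\alpha,m}\le2AD\|\cdot\|$. Take a chain as above, and write $F=G_1\cup\dots\cup G_m$ with $G_l\in S_\alpha$.

Let $\mathcal H_0$ be the partition of $\N$ obtained by cutting at $p_i$ and $p_{i+1}$ whenever $p_i$ is one of the points $\min G_l$. It has at most $2m+1$ intervals, and each $H\in\mathcal H_0$ has the following property.
\begin{itemize}
\item[$(**)$] A chain of at most $m$ moves between vectors of $Y$ supported in $H$, using subsets of $F$, multiplies the norm by at most $2D$.
\end{itemize}
This is clear if $H$ lies in one cell of $F$, in particular if $H=[p_i,p_{i+1})$. Otherwise $H$ contains no point $\min G_l$. Since only the cuts in $F\cap H$ matter, $(**)$ then follows from $(*)$.

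We refine $\mathcal H_0$ step by step. Given $\mathcal H_{l-1}$, call a cell of $F_l$ {\em crossing} if it is not contained in a member of $\mathcal H_{l-1}$. There are fewer than $|\mathcal H_{l-1}|$ crossing cells. Let $\mathcal H_l$ be obtained from $\mathcal H_{l-1}$ by also cutting at the ends of these cells. Then $|\mathcal H_l|\le3^l(2m+1)$. Each member of $\mathcal H_l$ either lies in a crossing cell of $F_l$ or is a union of cells of $F_l$.

Fix $H_l\in\mathcal H_l$, and let $H_l\subset H_{l-1}\subset\dots\subset H_0$ with $H_i\in\mathcal H_i$. Let $j\in[1,l]$ be the largest index such that $H_j$ lies in a crossing cell of $F_j$, and let $j=0$ if there is none. For $j<i\le l$ the set $H_i$ is a union of cells of $F_i$, so $H_{i-1}x_{i-1}\to H_ix_i$ is an $F_i$-move. By $(**)$,
$$\|H_lx_l\|\le2D\|H_jx_j\|.$$
Moreover $\|H_jx_j\|\le\|x_0\|$ if $j=0$, and $\|H_jx_j\|\le c\|x_{j-1}\|$ if $j>0$. Since $|\mathcal H_l|\le p_1$, the asymptotic $c_0$ estimate gives
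$$\|x_l\|\le2AD\max\Big(\|x_0\|,\ c\max_{j<l}\|x_j\|\Big).$$
As $2ADc=1$, induction on $l$ yields $\|x_l\|\le2AD\|x_0\|$. This completes the induction on $\alpha$.

In particular $\Gamma_{\alpha,1}$ is $2D$-tame. So for each $\alpha$ there is a block subspace $[y_i]$ such that $(y_i)_{i\in E}$ is block stable with constant $2D/c$ whenever $\{p_i:i\in E\}\in S_\alpha$. Apply Lemma \ref{index}. \pff

\bigskip

We now prove the converse of Proposition \ref{stable}. Its first ingredient is that, in an asymptotic $c_0$ space, a single bounded vector can serve any finite number of convex functions. Given a block subspace $Y$ and a Lipschitz convex function $\Phi$ on $X$, put
$$\overline\Phi=\inf_k\ \sup\{\Phi(v):\ v\in Y,\ v>k,\ \|v\|\le2\}.$$

\begin{lem}\label{merge}
Let the basis be asymptotic $c_0$ with constant $A$. Let $\Phi_1,\dots,\Phi_r$ be Lipschitz convex functions and let $t_s<\overline{\Phi_s}$. For every $k$ there is $h\in Y$ with $h>k$, $\|h\|\le2A$ and $\Phi_s(h)>t_s$ for all $s$.
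\end{lem}

\pf All limits are taken along a fixed free ultrafilter. Choose $v^s_n\in Y$ with $v^s_n>n$, $\|v_n^s\|\le2$ and $\lim_n\Phi_s(v^s_n)>t_s$. By the asymptotic $c_0$ estimate, each sequence $(v^s_n)_n$ is weakly null.

If $\Phi$ is Lipschitz and convex and $(v_n)$ is weakly null, then $x\mapsto\lim_n\Phi(x+v_n)$ is Lipschitz and convex. It is also at least $\Phi$, by weak lower semicontinuity. We use this first for $\Phi_s$, to drop the terms after the $s$-th. We then use it for $x\mapsto\lim_n\Phi_s(x+v^s_n)$, to drop the terms before the $s$-th. The result is
$$\lim_{n_1}\dots\lim_{n_r}\Phi_s(v^1_{n_1}+\dots+v^r_{n_r})\ge\lim_n\Phi_s(v^s_n)>t_s.$$
The iterated limit is a limit along a single ultrafilter on $\N^r$. So some $h=v^1_{n_1}+\dots+v^r_{n_r}$, with successive terms lying beyond $\max(k,r)$, satisfies all $r$ inequalities. Its norm is at most $2A$. \pff

Let $|\cdot|$ be an equivalent norm on $X$. For $u\in X$ and a rational vector $w$ with $\|w\|<1$, put
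$$V_Y(u,w)=\inf_k\ \sup\{|u+y|:\ y\in Y,\ y>k,\ \|w+y\|<1\}.$$
As a function of $u$, this is convex and $1$-Lipschitz for $|\cdot|$, and it is bounded at $u=0$ independently of $w$. We have $V_Z\le V_Y$ whenever a tail of $Z$ lies in $Y$.

Call $Y$ {\em stabilizing} if $V_Z=V_Y$ for all $Z\prec Y$. Every block subspace contains a stabilizing one. To find it, list the rational pairs $(u,w)$, each infinitely often. At the $k$-th step, pass to a block subspace which minimizes the $k$-th value up to $1/k$. Then diagonalize, and use continuity in $u$.

\begin{lem}\label{cut}
Let $Y$ be stabilizing and not contain $c_0$, and write $V=V_Y$. Let $t<V(u,w)$, $a>0$ and $k\ge\max\supp w$. There is a rational $z\in Y$, with $z>k$ and $\|z\|\le2a$, such that either $|u+z|>t$, or
$$\|z\|\ge a,\qquad\|w+z\|<1,\qquad V(u+z,w+z)>t.$$
\end{lem}

\pf Suppose not, and choose $\eta>0$ with $t+2\eta<V(u,w)$. Consider the rational $z\in Y$ with $z>k$, $a\le\|z\|\le2a$ and $\|w+z\|<1$. For each of them there is $k(z)$ such that
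\begin{equation}\label{tail}
|u+z+y|<t+\eta\quad\text{whenever }y\in Y,\ y>k(z),\ \|w+z+y\|<1.
\end{equation}
Choose $k<y_1<y_2<\dots$, nonzero rational multiples of basis vectors of $Y$, with $\sum|y_i|<\eta$. We also require $y_{n+1}>k(z)$ for each of the finitely many $z$ as above which are integer combinations of $y_1,\dots,y_n$.

Since $Y$ does not contain $c_0$, every tail of $[y_i]$ contains a rational vector $y=\sum c_iy_i$ with $\max\|c_iy_i\|<a\|y\|$. Let $Z$ be spanned by a block sequence of such vectors. By unconditionality, $\max\|c_iy_i\|\le a\|y\|$ for all $y=\sum c_iy_i$ in $Z$.

As $V_Z=V$, there is $y\in Z$ with $\|w+y\|<1$ and $|u+y|>t+2\eta$. Note that $\|y\|<1$. Round the coefficients of $y$ towards zero to integers. The new vector $y=\sum c_iy_i$ satisfies
$$\|w+y\|<1,\qquad|u+y|>t+\eta,\qquad\max\|c_iy_i\|\le a.$$
By our supposition $\|y\|>2a$. Let $z$ be the shortest initial sum of $\sum c_iy_i$ with norm at least $a$. Then $\|z\|\le2a$, $\|w+z\|<1$ and $y-z>k(z)$. This contradicts (\ref{tail}). \pff

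\begin{prop}\label{converse}
If the basis is asymptotic $c_0$ with constant $A$ and block stable with constant $B$, then $X$ has $24AB$-bounded distortion.
\end{prop}

\pf Let $|\cdot|$ be an equivalent norm. By perturbation, it suffices to find in each block subspace $Y$ a subspace on which the distortion is at most $18AB$. If $Y$ contains $c_0$, use James' theorem. So assume that it does not, and that $Y$ is stabilizing. Put $\lambda=V(0,0)>0$. Passing to a tail, we may assume that $|\cdot|\le\frac32\lambda\|\cdot\|$ on $Y$.

Choose $\delta_n>0$ so small that $\|v\|\le2A\sum\delta_n$ implies $\|v\|<1$ and $|v|<\lambda/4$. Let $\Lambda_n$ be the finite set of integer multiples of $\delta_n$ in $[-3AB,3AB]$. We construct integers $0=k_0<k_1<\dots$ and vectors $h_n\in Y$, supported in $J_n=(k_{n-1},k_n]$, with $1\le\|h_n\|\le2A$. We require that for all $a_i\in\Lambda_i$ $(i\le n)$, the vector $u=\sum_{i\le n}a_ih_i$ satisfy one of the following.
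\begin{itemize}
\item[(a)] $|u|>\lambda/2$.
\item[(b)] There is a rational $w$, supported in $[1,k_n]$, such that $\|w\|<1$, $\|J_iw\|\ge|a_i|$ for $i\le n$, and $V(u,w)>\lambda/2$.
\end{itemize}
For $n=0$, (b) holds with $w=0$.

Suppose stage $n$ is complete. To each of the finitely many $u$, and each nonzero $a\in\Lambda_{n+1}$, we attach a Lipschitz convex function $\Phi$ with $\overline\Phi>\lambda/2$. If $u$ satisfies (a), take $\Phi(v)=|u+av|$. Otherwise fix $w$ as in (b) and take
$$\Phi(v)=\max\Big(|u+av|,\ \sup_zV(u+av,w+z)\Big),$$
where $z$ runs over the rational vectors with $z>k_n$, $\|z\|\ge|a|$ and $\|w+z\|<1$. Lemma \ref{cut}, applied with $|a|$, provides arbitrarily far vectors $z$. Evaluating $\Phi$ at $v=z/a$ shows that $\overline\Phi\ge V(u,w)>\lambda/2$.

Apply Lemma \ref{merge} to these functions and to $\|\cdot\|$. We obtain $h_{n+1}>k_n$ with $1<\|h_{n+1}\|\le2A$ and $\Phi(h_{n+1})>\lambda/2$ for every $\Phi$. So each $u+ah_{n+1}$ either satisfies (a), or has a witness $z$ with $V(u+ah_{n+1},w+z)>\lambda/2$. Choose $k_{n+1}$ beyond $h_{n+1}$ and these finitely many witnesses. In the second case (b) then holds with $w+z$. For $a=0$ nothing changes. This completes the construction.

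In case (b) we have $\|J_iu\|\le2A\|J_iw\|$ for all $i$, so block stability gives $\|u\|<2AB$. Now let $x=\sum c_ih_i$ have norm $3AB$, and round each $c_i$ towards zero into $\Lambda_i$. The resulting vector $u$ has $\|u\|>3AB-1\ge2AB$, so it satisfies (a). Hence $|x|>\lambda/4$. Therefore
$$\frac{\lambda}{12AB}\|x\|\le|x|\le\frac32\lambda\|x\|$$
for all $x\in[h_n]$. \pff

We can now answer the Problem.

\begin{thm}\label{main}
For a Banach space $X$ the following are equivalent.
\begin{itemize}
\item[\rm(i)] No subspace of $X$ is arbitrarily distortable.
\item[\rm(ii)] Every subspace of $X$ contains a copy of $\ell_1$ or a block stable asymptotic $c_0$ basic sequence.
\end{itemize}
Thus every Banach space has a subspace which is isomorphic to $\ell_1$, or has a block stable asymptotic $c_0$ basis, or is arbitrarily distortable. Spaces of two different kinds among these three have no isomorphic subspaces.
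\end{thm}

\pf Assume (i), and consider a subspace which does not contain $\ell_1$. By the results of \cite{OTW}, \cite{T} and \cite{MT} recalled at the beginning, it contains a space of bounded distortion with an unconditional asymptotic $\ell_p$ basis, for some $1\le p\le\infty$. Renorm this space so that the basis is $1$-unconditional.

Suppose $p<\infty$. Condition (L) passes to block bases, so Propositions \ref{propL} and \ref{propR}, applied in turn, give a block basis with both (L) and (R). Its span has bounded distortion, contrary to Proposition \ref{dist}. Hence $p=\infty$, and Proposition \ref{stable} gives (ii).

Conversely, $\ell_1$ has bounded distortion by James' theorem. A space with a block stable asymptotic $c_0$ basis has bounded distortion by Proposition \ref{converse}, applied after a $1$-unconditional renorming. So neither embeds in an arbitrarily distortable space, and (ii) implies (i). For the last assertion it remains to note that a space with an asymptotic $c_0$ basis does not contain $\ell_1$, whereas every subspace of $\ell_1$ does. \pff

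\begin{cor}\label{cotype}
Suppose that $X$ has finite cotype, or has an asymptotic $\ell_p$ basis for some $1\le p<\infty$. Then $X$ has no arbitrarily distortable subspace if and only if every subspace of $X$ contains $\ell_1$.
\end{cor}

\pf By Theorem \ref{main} it suffices to see that $X$ contains no asymptotic $c_0$ basic sequence. The span of such a sequence contains $\ell_\infty^n$'s uniformly, which excludes finite cotype. In the second case, one of its block bases would be equivalent to a block basis of $X$. It would then be both asymptotic $c_0$ and asymptotic $\ell_p$, which is impossible. \pff

A space is {\em minimal} if it embeds in all its subspaces. Tomczak-Jaegermann \cite{T} obtained arbitrarily distortable subspaces from the absence of unconditional basic sequences. The absence of minimal subspaces is already enough.

\begin{cor}\label{minimal}
Every Banach space contains a minimal subspace or an arbitrarily distortable subspace.
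\end{cor}

\pf Since $\ell_1$ is minimal, it suffices to show that a space $X$ with a $1$-unconditional, block stable, asymptotic $c_0$ basis embeds in each of its block subspaces $Y$. We follow the argument of \cite{CJT}.

Every finite dimensional space $2$-embeds in some $\ell_\infty^k$, and any $k$ sufficiently far basis vectors of $Y$ span an $A$-isomorphic copy of $\ell_\infty^k$. So we can split $\N$ into finite intervals $J_1<J_2<\dots$ and choose linear maps $T_n:J_nX\to Y\cap J_{n+1}X$ with
$$\|v\|\le\|T_nv\|\le2A\|v\|.$$
Put $Tx=\sum_nT_nJ_nx$. If $x$ is supported on the $J_n$ with $n$ odd, block stability for the intervals $J_n\cup J_{n+1}$, $n$ odd, gives $B^{-1}\|x\|\le\|Tx\|\le2AB\|x\|$. The same holds for even $n$. The images of the odd and even parts of a vector have disjoint supports, so $T$ is an isomorphic embedding of $X$ into $Y$. \pff

\end{document}
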